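\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CS}{\mathcal{S}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SO}{\operatorname{SO}}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\Mp}{\operatorname{Mp}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\FJ}{\operatorname{FJ}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
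\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{subsection}

\begin{document}
\title{Quadratic twists of symplectic $L$-functions of degree four.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Pi$ be a cuspidal automorphic representation of $\GL_4$ of
symplectic type over a number field. We show that if one quadratic twist
of $\Pi$ has root number $+1$, then infinitely many quadratic twists have
non-zero central $L$-value. We also prove the corresponding simultaneous
non-vanishing theorem for any two cuspidal representations of $\PGL_2$.
The number field, the ramification and the archimedean components are
arbitrary. The new ingredient is a local-global principle for Whittaker
coefficients on the metaplectic group $\Mp_4$, which we combine with the
multiplicity formula of Gan and Ichino.
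\end{abstract}
\maketitle
\tableofcontents

\section{Introduction.}\label{sec:intro}

\subsection{}
Let $F$ be a number field, and let $\Pi$ be a self-dual cuspidal
automorphic representation of $\GL_n(\A_F)$. One expects that the central
values $L(1/2,\Pi\otimes\chi)$ can vanish for all quadratic characters
$\chi$ only if the functional equation forces them to. For $\PGL_2$ this
is a theorem of Waldspurger \cite{Wal91}, which was reproved and extended
by Friedberg and Hoffstein \cite{FH95}. For $n=3$ the average of the twists
was studied in \cite{BFH04}. There has recently been progress in degree
four over $\Q$. Li \cite{Li24} evaluated the second moment of the quadratic
twists of a holomorphic eigenform. Non-vanishing twists by Dirichlet
characters were found for pairs of modular forms in \cite{BFKMMS}, and for
$\GL_4$ in \cite{RY23}. For elliptic curves over $\Q$, the preprint
\cite{Ope26} shows that the mean analytic rank of the quadratic twists is
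$1/2$, which gives simultaneous non-vanishing for any finite set of such
curves whose signs allow it.

The problem in degree four is left open by these results. The moment in
\cite{Li24} is that of a square, and does not concern two different forms
or a cusp form on $\GL_4$. The characters in \cite{BFKMMS} and \cite{RY23}
have unrestricted order, and \cite{Ope26} is about elliptic curves. We know
of no earlier result which produces even one quadratic $\chi$ for a general
symplectic $\Pi$ on $\GL_4$, or for a general pair of Maass forms. The lack
of such a result in higher rank is the obstacle that Gan and Ichino had to
avoid in their work on the Shimura--Waldspurger correspondence; see the
introduction to \cite{GI18}.

We solve the problem for all symplectic $L$-functions of degree four. By a
\emph{parameter} we mean an isobaric sum $\Pi=\boxplus_i\Pi_i$ on
$\GL_4(\A_F)$ of distinct cuspidal representations of symplectic type. Thus
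either $\Pi$ is cuspidal and $L(s,\Pi,\wedge^2)$ has a pole at $s=1$, or
$\Pi=\Pi_1\boxplus\Pi_2$ for two distinct cuspidal representations of
$\PGL_2(\A_F)$. The main result is the following (Theorem \ref{thm:main}).

\begin{ithm}\label{ithm:A}
Let $F$ be a number field, let $\Pi=\boxplus_i\Pi_i$ be a parameter, and
let $S$ be a finite set of places of $F$. Let $\chi_0$ be a quadratic
character such that $\epsilon(1/2,\Pi_i\otimes\chi_0)=1$ for every $i$.

Then there are infinitely many quadratic characters $\chi$ such that
$\chi_v=\chi_{0,v}$ for all $v\in S$ and $L(1/2,\Pi\otimes\chi)\ne0$.
\end{ithm}

The existence of $\chi_0$ is plainly necessary. The theorem applies to
spinor $L$-functions of general type and to symmetric cube $L$-functions,
when the central character is trivial. It shows, for instance, that any two
even Hecke--Maass cusp forms for $\SL_2(\Z)$ have infinitely many
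simultaneously non-vanishing quadratic twists.

Like Waldspurger, we work on the metaplectic group. Suppose that
$\chi_0=1$. By \cite{GI18}, there is a cuspidal representation $\pi$ of
$\Mp_4(\A_F)$ with parameter $\Pi$ which is generic at every place. Its
Whittaker coefficients $W_D$ are indexed by $D\in F^\times$, and by
\cite{Fur95}, if $W_D\ne0$ then $L(1/2,\Pi\otimes\chi_D)\neq0$. Local
genericity does not force any given $W_D$ to be non-zero. We prove that it
does force this for some $D$ in prescribed local square classes (Theorem
\ref{thm:local-global}).

\begin{ithm}\label{ithm:B}
Let $\pi$ be a genuine cuspidal representation of $\Mp_4(\A_F)$, let
$D_0\in F^\times$, and let $S$ be a finite set of places containing the
infinite places. Assume that $\pi_v$ is $D_0$-generic for $v\in S$, and
that for $v\notin S$ it is a quotient of a principal series with exponents
in $(-1/2,1/2)$.

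Then $\pi$ is globally $D$-generic for some $D\in F^\times$ such that
$D/D_0$ is a square at every place of $S$.
\end{ithm}

The proof uses the Fourier coefficients of $\pi$ along the Siegel
parabolic, which are indexed by binary quadratic forms $T$. As
Piatetski-Shapiro observed for the linear group \cite{PS83}, a cusp form
is generic as soon as it has a non-zero coefficient at an isotropic $T$. An
approximation argument, of the kind used by Howe \cite{How81}, gives
non-zero coefficients at forms $T=\diag(\alpha,\delta)$ which are isotropic
at the places in $S$. The difficulty is to pass from such a form to the
globally isotropic form $\diag(\alpha,-\alpha)$.

The coefficients at these two forms are the $\delta$-th and the
$(-\alpha)$-th coefficients of a single object, the Fourier--Jacobi
coefficient of index $\alpha$. Because $\pi$ is genuine, this object lives
on the \emph{linear} group $\SL_2$. A local calculation shows that its
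constituents are $(-\alpha)$-generic at every place outside $S$, however
ramified they are there. Inside $S$, the numbers $\delta$ and $-\alpha$ lie
in the same square class. On $\SL_2$, unlike on its double cover, a
cuspidal representation which is generic everywhere for a given character
is globally generic for that character. This lets us replace $\delta$ by
$-\alpha$. No moment of $L$-functions is estimated.

Fourier coefficients of cusp forms have been used to study central values
in \cite{GJR04} and \cite{JZ20}, and Liu and Xu \cite{LX23} used
Fourier--Jacobi descent to give another proof of Waldspurger's theorem. Our
local calculation is in essence a case of the local Gan--Gross--Prasad
conjecture \cite{Ato18}, although we prove it directly.

Theorem \ref{ithm:B} does not use the endoscopic classification of
\cite{Art13}. Theorem \ref{ithm:A} does, through \cite{GI18} and
\cite{Ish24}, and so it relies on the same foundations as those works (see
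\cite{AGIKMS} for an account of these). We obtain no lower bound for the
number of $\chi$ of bounded conductor. We also do not treat degree
$2n\ge6$, where the same argument leads only to coefficients attached to
the subregular unipotent orbit.

The paper is arranged as follows. Section \ref{sec:defs} introduces the
Fourier coefficients and states the two results that we quote about the
Shimura--Waldspurger correspondence. Section \ref{sec:transfer} carries out
the passage from $\delta$ to $-\alpha$. Theorem \ref{ithm:B} is proved in
Section \ref{sec:whittaker}, and Theorem \ref{ithm:A} and its corollaries
in Section \ref{sec:main}. Appendix \ref{app:SL2} contains what we need
about cusp forms on $\SL_2$.

\subsection{Notation and conventions}
We write $\A=\A_F$, and fix a non-trivial character $\psi$ of
$F\backslash\A$. Its local components are also written $\psi$. If $S$ is a
finite set of places then $F_S=\prod_{v\in S}F_v$, and $\A=F_S\times\A^S$.
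For $D\in F^\times$, the character attached to $F(\sqrt D)/F$ is $\chi_D$.
The trivial character counts as quadratic. If $X$ is a unipotent group over
$F$, then $[X]=X(F)\backslash X(\A)$ has volume one.

Cuspidal representations are irreducible and unitary, and groups act on
automorphic forms by right translation. If $\xi$ is a character of a group
$X$, an \emph{$(X,\xi)$-functional} on a representation is a linear form
$\ell$ with $\ell\circ g=\xi(g)\ell$ for all $g\in X$. At the infinite
places we use Fr\'echet spaces of smooth vectors, and all functionals are
required to be continuous in the archimedean variables. A function on
$F_S^r$ is \emph{smooth} if it is $C^\infty$ in the archimedean variables
and locally constant in the others. We write $\CS(\cdot)$ for spaces of
Schwartz--Bruhat functions.

\section{Definitions}\label{sec:defs}

\subsection{}
Let $G=\Sp_4$ act on column vectors, with symplectic basis
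$e_1,e_2,f_1,f_2$. For $a\in\GL_2$ and $b$ in the space $\Sym_2$ of
symmetric matrices, put
\[
m(a)=\begin{pmatrix}a&0\\0&{}^ta^{-1}\end{pmatrix},\qquad
n(b)=\begin{pmatrix}1&b\\0&1\end{pmatrix}.
\]
These generate the Siegel parabolic $P$, whose unipotent radical is
$N=\{n(b)\}$. Put
\begin{gather*}
x(t)=m\mat{1}{t}{0}{1},\qquad h(s)=m\mat{1}{0}{0}{s},\\
y(t)=n\mat{0}{t}{t}{0},\qquad z(t)=n\mat{t}{0}{0}{0},\qquad
u(t)=n\mat{0}{0}{0}{t}.
\end{gather*}
The elements $x(r)y(t)z(t')$ form a Heisenberg group $H$, with centre
$Z=\{z(t)\}$. It is the unipotent radical of the other maximal parabolic.
We identify $\SL_2$ with the symplectic group of $\langle e_2,f_2\rangle$,
which contains $u(t)$ and $h(s)$. The stabiliser of $e_1$ in $G$ is the
Jacobi group $J=\SL_2\ltimes H$. Define $w\in\SL_2(F)$ by $we_2=-f_2$ and
$wf_2=e_2$. Then
\begin{equation}\label{eq:relations}
\begin{gathered}
x(r)u(t)x(-r)=u(t)y(rt)z(r^2t),\qquad x(r)y(t)x(-r)=y(t)z(2rt),\\
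x(r)h(s)=h(s)x(rs),\qquad wy(t)w^{-1}=x(t),\qquad wx(t)w^{-1}=y(-t).
\end{gathered}
\end{equation}

Let $U=\{x(r)n(b)\}$, a maximal unipotent subgroup of $G$. For a scalar $D$
and a symmetric matrix $T$ we define characters
\[
\psi_{U,D}(x(r)n(b))=\psi(r+Db_{22}),\qquad \psi_{N,T}(n(b))=\psi(\tr Tb).
\]
The restriction of $\psi_{U,D}$ to $H$ does not depend on $D$, and we call
it $\psi_H$. By \eqref{eq:relations}, if $\mu$ is an
$(H,\psi_H)$-functional, then $\mu\circ wu(t)$ is equivariant under $H$ for
the character
\begin{equation}\label{eq:shear}
x(r)y(t')z(t'')\mapsto\psi(t'-tr).
\end{equation}
We write $T[a]={}^taTa$, and we set $T_0=\mat{0}{1/2}{1/2}{0}$, so that
$\psi_{N,T_0}(n(b))=\psi(b_{12})$.

Let $\tG=\Mp_4$ be the metaplectic double cover of $G$, over a local field
or over $\A$. It splits uniquely over $G(F)$ and over each unipotent
subgroup. By uniqueness, these splittings are compatible with each other
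and with conjugation, and we use them without comment. Any other element of
$G$ acts on a genuine representation through a lift to $\tG$. We mention
the choice of lift only when the resulting sign could matter.

\subsection{}
Let $\pi$ be a genuine cuspidal representation of $\tG(\A)$, and let $V$ be
its space of smooth vectors. If $S$ is a finite set of places containing
the infinite places, then $V=V_S\otimes V^S$, where $V_S$ is a
representation of $\tG(F_S)$ and $V^S$ is a representation of $\tG(\A^S)$.
For $\varphi\in V$, $T\in\Sym_2(F)$ and $D\in F^\times$, set
\[
A_T(\varphi)=\int_{[N]}\varphi\,\psi_{N,T}^{-1},\qquad
W_D(\varphi)=\int_{[U]}\varphi\,\psi_{U,D}^{-1},\qquad
\Lambda(\varphi)=\int_{[H]}\varphi\,\psi_H^{-1}.
\]

\begin{defn}
We say that $\pi$ is \emph{globally $D$-generic} if $W_D\ne0$ on $V$. We
say that $\pi_v$ is \emph{$D$-generic} if it has a non-zero
$(U(F_v),\psi_{U,D})$-functional.
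\end{defn}

\begin{lem}\label{lem:expansions}
Let $\varphi\in V$ and $\alpha\in F^\times$.
\begin{enumerate}
\item If $\gamma\in\GL_2(F)$, then
$A_T(m(\gamma)\varphi)=A_{T[\gamma]}(\varphi)$.
\item We have $\Lambda(\varphi)=\sum_{D\in F^\times}W_D(\varphi)$.
\item If $W_\alpha=0$ on $V$, then $A_{\diag(\alpha,0)}=0$ on $V$.
\item If $\Lambda(wu(t)\varphi)=0$ for all $t\in\A$, then
$A_{T_0}(\varphi)=0$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) is a change of variables. For (2), expand the function
$t\mapsto\Lambda(u(t)\varphi)$ on $F\backslash\A$ in a Fourier series. Its
$D$-th coefficient is $W_D(\varphi)$ for $D\neq0$. Its constant term
factors through the constant term of $\varphi$ along $N$, and so vanishes.

For (3), it is enough by (1) to consider $T=\diag(0,\alpha)$. Expand the
function $r\mapsto A_T(x(r)\varphi)$ on $F\backslash\A$. Its constant term
factors through the constant term of $\varphi$ along $H$. For $\xi\ne0$ its
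$\xi$-th coefficient is $W_\alpha(m(\diag(\xi,1))\varphi)$. All of these
vanish.

For (4), let $\varphi_Z$ be the constant term of $\varphi$ along $Z$. Its
restriction to $H(\A)$ is a function on the abelian group $[H/Z]$. For
$\xi\in F$, the Fourier coefficient of this function for the character
$x(r)y(t')\mapsto\psi(t'-\xi r)$ is $\Lambda(wu(\xi)\varphi)$, by
\eqref{eq:shear}. Therefore
\[
\int_{F\backslash\A}\varphi_Z(y(t'))\psi(-t')\,dt'
=\sum_{\xi\in F}\Lambda(wu(\xi)\varphi).
\]
Replace $\varphi$ by $u(t)\varphi$ and integrate over
$t\in F\backslash\A$. The left side gives $A_{T_0}(\varphi)$, and the right
side gives $0$.
\end{proof}

To control $D$ at the places in $S$, we will keep track of the vectors in
$V_S$ which a given Fourier coefficient fails to detect.

\begin{defn}
For $T\in\Sym_2(F)$, let
\[
K_S(T)=\{\phi\in V_S: A_T(\phi\otimes\phi')=0\text{ for all }\phi'\in V^S\}.
\]
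\end{defn}

Let $\gamma\in\GL_2(F)$, with image $\gamma_S$ in $\GL_2(F_S)$. Lemma
\ref{lem:expansions}(1) gives
\begin{equation}\label{eq:rational}
K_S(T[\gamma])=m(\gamma_S)^{-1}K_S(T).
\end{equation}

\subsection{}
Let $k$ be a non-archimedean completion of $F$. A \emph{genuine principal
series} of $\tG(k)$ is a representation obtained by normalised induction
from $P(k)$, starting from the twist of a normalised principal series
$\tau=\mu_1\times\mu_2$ of $\GL_2(k)$ by the usual unitary genuine
character. Its \emph{exponents} are the real numbers $s_1,s_2$ with
$|\mu_i|=|\cdot|^{s_i}$.

\begin{defn}
An irreducible representation of $\tG(k)$ is \emph{good} if it is a
quotient of a genuine principal series whose exponents lie in
$(-1/2,1/2)$.
\end{defn}

We use the theta correspondence between $\tG$ and the split group $\SO_5$
of the form $q=X_1X_2+X_3X_4+X_5^2$. The Weil representation is normalised
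so that, on functions of a pair of vectors, $n(b)$ acts by $\psi(\tr Qb)$,
where $Q$ is the Gram matrix of the pair and its diagonal entries are the
values of $q$. Other normalisations amount to rescaling $\psi$, and the
results quoted below hold for every $\psi$.

Let $\Pi$ be a parameter, as defined in the introduction. We say that $\pi$
\emph{has parameter} $\Pi$ if, for almost all $v$, the representation
$\pi_v$ is the theta lift of the unramified representation of $\SO_5(F_v)$
with the Satake parameter of $\Pi_v$. In this case
\begin{equation}\label{eq:good}
\pi_v\text{ is good for almost all }v.
\end{equation}
Indeed, for almost all $v$ we have
$\Pi_v=\mu_1\times\mu_2\times\mu_2^{-1}\times\mu_1^{-1}$, and $\pi_v$ is a
constituent of the genuine principal series attached to $(\mu_1,\mu_2)$. It
is therefore a quotient of a Weyl conjugate of that principal series. The
exponents lie in $(-1/2,1/2)$ by \cite{JS81}.

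The next two theorems are known, and they are the only facts about
parameters that we use.

\begin{thm}\label{thm:GI}
Let $\Pi=\boxplus_i\Pi_i$ be a parameter with $\epsilon(1/2,\Pi_i)=1$ for
every $i$. Then there is a genuine cuspidal representation $\pi$ of
$\tG(\A)$ with parameter $\Pi$, such that $\pi_v$ is $1$-generic for every
$v$.
\end{thm}
\begin{proof}
The members $\pi_{\eta_v}$ of the local packet attached to $\Pi_v$ are
indexed by the characters $\eta_v$ of a component group, and each $\Pi_i$
determines an element $a_i$ of that group. By Theorem 1.4 of \cite{GI18},
the representation $\otimes_v\pi_{\eta_v}$ occurs in the discrete spectrum
if and only if $\prod_v\eta_v(a_i)=\epsilon(1/2,\Pi_i)$ for all $i$. (The
hypothesis made there on non-split orthogonal groups is established in
\cite{Ish24}.) It is then cuspidal, by Section 4 of \cite{GI18}. We take
every $\eta_v$ to be trivial.

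It is a standard property of these packets that the member with trivial
character is $1$-generic. If $\Pi_v$ is tempered, this member is the theta
lift of a tempered generic representation of $\SO_5(F_v)$, and the
correspondence preserves genericity. See \cite{GS12} for finite $v$,
\cite{AB98} for infinite $v$, and the summary in Section 1.2 of
\cite{GI18}. In general $\Pi_v$ is almost tempered, and by Section 5 of
\cite{GI18} the member in question is irreducibly induced from a generic
representation of a general linear group and the member with trivial
character of a smaller tempered packet. It is therefore again $1$-generic.
\end{proof}

\begin{thm}\label{thm:Furusawa}
Let $\pi$ be a genuine cuspidal representation of $\tG(\A)$ with parameter
$\Pi$. If $\pi$ is globally $D$-generic, then
$L(1/2,\Pi\otimes\chi_D)\ne0$.
\end{thm}
\begin{proof}
Replacing $\psi$ by $t\mapsto\psi(Dt)$ changes the parameter of $\pi$ to
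$\Pi\otimes\chi_D$ (Remark 1.3 of \cite{GI18}), so we may assume that
$D=1$. This case is contained in \cite{Fur95} and Chapter 11 of
\cite{GRS11}. The result there is that the theta lift of a globally
$1$-generic $\pi$ to $\SO_5$ is non-zero and generic, and that there are
two possibilities. Either $\pi$ also lifts to a smaller orthogonal group,
or the lift to $\SO_5$ is cuspidal and its standard $L$-function is
non-zero at $1/2$. In the first case almost every $\Pi_v$ would have an
exponent equal to $1/2$, contrary to \cite{JS81}.
\end{proof}

\section{A transfer theorem}\label{sec:transfer}

\subsection{}
Fix $\alpha\in F^\times$. Let $\omega$ be the Weil representation of the
preimage of $J$ in $\tG$ on which $z(t)$ acts by $\psi(\alpha t)$. Locally
or adelically, it is a genuine representation on Schwartz functions of one
variable, and
\begin{equation}\label{eq:weil}
\begin{aligned}
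\omega(y(t)z(t')x(r'))\Phi(r)&=\psi(\alpha(t'+2rt))\,\Phi(r+r'),\\
\omega(u(t))\Phi(r)&=\psi(\alpha r^2t)\,\Phi(r),\\
\omega(h(s))\Phi(r)&=\zeta\,|s|^{1/2}\,\Phi(sr).
\end{aligned}
\end{equation}
Here $\zeta$ is a root of unity depending on the lift of $h(s)$. The tensor
product of the complex conjugate $\overline\omega$ with a genuine
representation is a representation of the linear group $J$.

A representation of $\SL_2(k)$ is called \emph{$\delta$-generic} if it has
a non-zero functional which is equivariant for the character
$u(t)\mapsto\psi(\delta t)$.

\begin{lem}\label{lem:local}
Let $k$ be a non-archimedean completion of $F$, and let $\pi_k$ be a good
representation of $\tG(k)$. Let $\sigma$ be an irreducible unitarisable
representation of $\SL_2(k)$, regarded as a representation of $J(k)$. If
there is a non-zero $J(k)$-equivariant map
$\pi_k\otimes\overline\omega\to\sigma$, then $\sigma$ is
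$(-\alpha)$-generic.
\end{lem}
\begin{proof}
In this proof we identify algebraic groups with their $k$-points. We may
replace $\pi_k$ by a genuine principal series $I$, induced from
$\tau=\mu_1\times\mu_2$, with exponents $s_i\in(-1/2,1/2)$.

The map $g\mapsto g^{-1}\langle e_1,e_2\rangle$ identifies $P\backslash G$
with the set of Lagrangian planes. Let $I_0\subset I$ consist of the
sections supported on the open set of planes which do not contain $e_1$. If
$g$ lies outside this open set, then $gz(t)g^{-1}$ is a transvection along
the vector $ge_1\in\langle e_1,e_2\rangle$, and so it lies in $N$. Hence
$Z$ acts trivially on $I/I_0$. Since $Z$ acts on $\overline\omega$ by a
non-trivial character and acts trivially on $\sigma$, the given map is
non-zero on $I_0\otimes\overline\omega$.

The group $H$ acts transitively on the vectors which pair with $e_1$ as
$f_1$ does. It follows that the open set is a single $J$-orbit, namely that
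of $L=\langle e_2,f_1\rangle$. The stabiliser of $L$ in $J$ is
$R=\{h(s)u(t)y(t')\}$. On the basis $e_2,f_1$ of $L$, the elements $h(s)$,
$u(t)$ and $y(t')$ act by $\diag(s,1)$, $1$ and $\mat{1}{t'}{0}{1}$. So
$I_0$ is the unnormalised compact induction from $R$ to $J$ of the space of
$\tau$, on which
\begin{itemize}
\item $u(t)$ acts trivially,
\item $y(t')$ acts by $\tau\mat{1}{t'}{0}{1}$, and
\item $h(s)$ acts by $|s|^{3/2}\tau(\diag(s,1))$, up to a root of unity.
\end{itemize}
The group $J$ is unimodular, and the modulus character of $R$ takes the
value $|s|^3$ on $h(s)$. Frobenius reciprocity therefore gives a non-zero
linear form $\beta$ on $\tau\otimes\overline{\CS(k)}\otimes\sigma^\vee$
which is invariant under $u(t)$ and $y(t')$, and which satisfies
$\beta\circ h(s)=|s|^3\beta$. There are two cases.

Suppose that $\beta$ is non-zero on
$\tau\otimes\overline{\CS(k^\times)}\otimes\sigma^\vee$. Since $u(t)$ acts
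trivially on $\tau$, the $u(k)$-coinvariants of
$\overline{\CS(k^\times)}\otimes\sigma^\vee$ are non-zero. They form a
non-degenerate module over the algebra $\CS(k^\times)$, so they have a
non-zero stalk at some $r\in k^\times$. By \eqref{eq:weil}, this stalk is
the twisted Jacquet module of $\sigma^\vee$ for the character
$u(t)\mapsto\psi(\alpha r^2t)$. Conjugating by $h(r)$, we find that
$\sigma^\vee$ is $\alpha$-generic. As $\sigma^\vee\cong\overline\sigma$, it
follows that $\sigma$ is $(-\alpha)$-generic.

Otherwise $\beta$ factors through evaluation at $0$. It then defines a
non-zero pairing between the Jacquet modules of $\tau$ and of
$\sigma^\vee$. The characters by which $\diag(s,1)$ acts on the
unnormalised Jacquet module of $\tau$ have absolute values
$|s|^{1/2+s_i}$. So $h(s)$ acts on some quotient of the unnormalised
Jacquet module of $\sigma^\vee$ by a character $\nu$ satisfying
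\[
|s|^{3/2}\cdot|s|^{1/2+s_i}\cdot|s|^{1/2}\cdot|\nu(s)|=|s|^3
\]
for some $i$. Thus $|\nu|=|\cdot|^{1/2-s_i}$, and $\sigma^\vee$ embeds in a
normalised principal series of $\SL_2(k)$ with exponent
$-1/2-s_i\in(-1,0)$. A principal series of $\SL_2(k)$ can be reducible only
if its exponent is $0$ or $\pm1$. Hence $\sigma$ is a full principal
series, and so it is $\delta$-generic for every $\delta\in k^\times$.
\end{proof}

\subsection{}
We return to the cuspidal representation $\pi$. For $\Phi\in\CS(\A)$, the
theta function $\theta_\Phi(j)=\sum_{\xi\in F}\omega(j)\Phi(\xi)$ is left
invariant under $J(F)$. For $\varphi\in V$ and $g\in\SL_2(\A)$, put
\[
\FJ(\varphi\otimes\overline\Phi)(g)
=\int_{[H]}\varphi(jg)\,\overline{\theta_\Phi(jg)}\,dj.
\]
The integrand is a product of two genuine functions, so it does not depend
on the lift of $g$. We obtain a $J(\A)$-equivariant map $\FJ$ from
$V\otimes\overline{\CS(\A)}$ to the smooth functions on
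$\SL_2(F)\backslash\SL_2(\A)$, on which $H(\A)$ acts trivially. The
functions in its image have uniform moderate growth, because $\theta_\Phi$
does and because $\varphi$ and its derivatives are bounded.

For such a function $f$ and for $\delta\in F$, we write
\[
c_\delta(f)=\int_{F\backslash\A}f(u(t))\psi(-\delta t)\,dt.
\]
We also define $E:V\otimes\overline{\CS(\A)}\to V$ by
\[
E(\varphi\otimes\overline\Phi)=\int_\A\overline{\Phi(r)}\,x(r)\varphi\,dr.
\]

\begin{lem}\label{lem:unfold}
For every $\delta\in F$ we have
$c_\delta\circ\FJ=A_{\diag(\alpha,\delta)}\circ E$.
\end{lem}
\begin{proof}
Put
\[
\varphi_\alpha(g)=\int_{(F\backslash\A)^2}
\varphi(y(t)z(t')g)\psi(-\alpha t')\,dt\,dt'.
\]
Writing $\theta_\Phi(j)=\sum_\xi\omega(x(\xi)j)\Phi(0)$ and unfolding, we
get
\[
\FJ(\varphi\otimes\overline\Phi)(g)
=\int_\A\varphi_\alpha(x(r)g)\,\overline{\omega(g)\Phi(r)}\,dr.
\]
Now take $g=u(t)$. By \eqref{eq:relations} we have
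$\varphi_\alpha(x(r)u(t))=\psi(\alpha r^2t)\varphi_\alpha(u(t)x(r))$, and
by \eqref{eq:weil} the factor $\psi(\alpha r^2t)$ cancels. Integrating
against $\psi(-\delta t)$ gives the result.
\end{proof}

The following theorem compares the Fourier coefficients at two forms which
are equivalent over $F_S$, but in general not over $F$.

\begin{thm}\label{thm:transfer}
Let $S$ be a finite set of places containing the infinite places, and
assume that $\pi_v$ is good for all $v\notin S$. Let
$\alpha,\delta\in F^\times$ and $s\in F_S^\times$ satisfy
$\delta=-\alpha s^2$ in $F_S$, and assume that $W_\alpha=0$ on $V$. Then
\[
h(s)^{-1}K_S(\diag(\alpha,-\alpha))\subset K_S(\diag(\alpha,\delta)).
\]
\end{thm}
\begin{proof}
The map $E$ is the tensor product of maps
\[
E_S:V_S\otimes\overline{\CS(F_S)}\to V_S,\qquad
E^S:V^S\otimes\overline{\CS(\A^S)}\to V^S.
\]
Both are surjective. At the finite places this holds because the
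representations are smooth, and at the infinite places it is the theorem of
Dixmier and Malliavin \cite{DM78}. Since $x(r)h(s)=h(s)x(rs)$, the last
formula in \eqref{eq:weil} shows that $E_S\circ h(s)^{-1}$ is a non-zero
multiple of $h(s)^{-1}\circ E_S$.

Let $\phi\in K_S(\diag(\alpha,-\alpha))$ and $\phi'\in V^S$. Choose $\eta$
and $\eta'$ with $E_S(\eta)=\phi$ and $E^S(\eta')=\phi'$, and put
$f=\FJ(\eta\otimes\eta')$. We check that $f$ satisfies the hypotheses of
Proposition \ref{prop:SL2} with $\delta_0=-\alpha$.
\begin{itemize}
\item By Lemmas \ref{lem:unfold} and \ref{lem:expansions}(3), we have
$c_0\circ\FJ=0$. Thus $f$ is cuspidal. Since it has uniform moderate
growth, $f$ and all of its derivatives are rapidly decreasing (Section I.2
of \cite{MW95}), and hence square-integrable.
\item Let $\sigma$ be a cuspidal representation of $\SL_2(\A)$ to which $f$
has a non-zero projection, and let $v\notin S$. Compose $\FJ$ with this
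projection and fix suitable data away from $v$. This gives a non-zero
$J(F_v)$-equivariant map $\pi_v\otimes\overline\omega_v\to\sigma_v$. By
Lemma \ref{lem:local}, $\sigma_v$ is $(-\alpha)$-generic.
\item For $g\in\SL_2(\A^S)$, Lemma \ref{lem:unfold} gives
\[
c_{-\alpha}(gf)=A_{\diag(\alpha,-\alpha)}(\phi\otimes E^S(g\eta'))=0.
\]
\end{itemize}
We conclude that $c_\delta(h(s)^{-1}f)=0$. By Lemma \ref{lem:unfold}, this
number is a non-zero multiple of
$A_{\diag(\alpha,\delta)}(h(s)^{-1}\phi\otimes\phi')$. As $\phi'$ was
arbitrary, the theorem follows.
\end{proof}

\section{Whittaker coefficients}\label{sec:whittaker}

\subsection{}
We continue with a genuine cuspidal representation $\pi$, and a finite set
$S$ containing the infinite places. We will construct vectors in $V_S$ by
prescribing them one frequency at a time.

\begin{lem}\label{lem:glue}
Let $X$ be one of the abelian groups $x(F_S)$, $u(F_S)$ and $N(F_S)$, and
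let $\widehat X$ be its Pontryagin dual. Let $\xi\mapsto\phi(\xi)$ be a
smooth, compactly supported function from $\widehat X$ to $V_S$. Then there
is a vector $\phi^*\in V_S$ such that
\[
\ell(\phi^*)=\ell(\phi(\xi))
\]
for every $\xi\in\widehat X$ and every $(X,\xi)$-functional $\ell$ on
$V_S$.
\end{lem}
\begin{proof}
The Fourier transform
$\widehat\phi(g)=\int_{\widehat X}\xi(g)^{-1}\phi(\xi)\,d\xi$ is a
$V_S$-valued Schwartz function on $X$. Since $V_S$ has moderate growth, the
integral $\phi^*=\int_Xg\cdot\widehat\phi(g)\,dg$ converges in $V_S$. If
the two measures are dual to each other, then Fourier inversion gives
\[
\ell(\phi^*)=\int_X\xi(g)\,\ell(\widehat\phi(g))\,dg=\ell(\phi(\xi)).
\qedhere
\]
\end{proof}

Fix $D_0\in F^\times$, and let $C=D_0(F_S^\times)^2$, an open subset of
$F_S$. If the Whittaker coefficients in this square class all vanish, then
there is a vector which is detected by the isotropic form $T_0$ locally,
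but not globally.

\begin{prop}\label{prop:vector}
Assume that $\pi_v$ is $D_0$-generic for all $v\in S$, and that $W_D=0$ on
$V$ for all $D\in F^\times\cap C$. Then there is a vector
$\phi\in K_S(T_0)$, and an $(N(F_S),\psi_{N,T_0})$-functional $\ell$ on
$V_S$, such that $\ell(\phi)\ne0$.
\end{prop}
\begin{proof}
Let $\lambda$ be a non-zero $(U(F_S),\psi_{U,D_0})$-functional on $V_S$,
and choose $\phi_0$ with $\lambda(\phi_0)=1$. Let $\beta_0$ be a smooth
function on $F_S$ with compact support in $C$, and with $\beta_0(D_0)=1$.
Apply Lemma \ref{lem:glue} to the group $u(F_S)$, prescribing the vector
$\beta_0(D)\phi_0$ at the character $u(t)\mapsto\psi(Dt)$. We obtain
$\phi_1\in V_S$ such that $\lambda(\phi_1)=1$ and
\[
W_D(\phi_1\otimes\phi')=\beta_0(D)\,W_D(\phi_0\otimes\phi')=0
\]
for all $D\in F^\times$ and $\phi'\in V^S$. By Lemma
\ref{lem:expansions}(2),
\begin{equation}\label{eq:Lambda}
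\Lambda(\phi_1\otimes\phi')=0\quad\text{for all }\phi'\in V^S.
\end{equation}

Write the action of $w$ on $V$ as $w_S\otimes w^S$, and let $\beta_1$ be a
smooth, compactly supported function on $F_S$ with integral $1$. Apply
Lemma \ref{lem:glue} to the group $x(F_S)$, prescribing the vector
$\beta_1(t)u(-t)w_S^{-1}\phi_1$ at the character $x(r)\mapsto\psi(-tr)$. By
\eqref{eq:shear}, the resulting vector $\phi$ satisfies
\begin{equation}\label{eq:profile}
\mu(w_Su(t)\phi)=\beta_1(t)\mu(\phi_1)
\end{equation}
for every $t\in F_S$ and every $(H(F_S),\psi_H)$-functional $\mu$ on $V_S$.
This applies to the functionals $\Lambda(\cdot\otimes\phi')$. In view of
\eqref{eq:Lambda}, we get $\Lambda(wu(t)(\phi\otimes\phi'))=0$ for all
$t\in\A$ and $\phi'\in V^S$. Lemma \ref{lem:expansions}(4) now shows that
$\phi\in K_S(T_0)$.

It remains to construct $\ell$. For $\eta\in V_S$, put
\[
\ell(\eta)=\int_{F_S}\lambda(w_Su(t)\eta)\,dt.
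\]
To see that this converges, note that by \eqref{eq:shear}, replacing $\eta$
by $x(r)\eta$ multiplies the integrand by $\psi(-tr)$. As $\eta$ is smooth,
the integrand has compact support in the non-archimedean variables. In the
archimedean variables, moderate growth gives a bound $(1+\|t\|)^Bp(\eta)$,
where $B$ is a constant and $p$ is a continuous seminorm. Applying this
bound to derivatives of $\eta$ along the group $x(F_\infty)$, we gain any
desired power of $(1+\|t\|)^{-1}$. So the integral converges, and $\ell$ is
continuous.

The functional $\ell$ is invariant under $u(F_S)$ and $z(F_S)$, and by
\eqref{eq:shear} we have $\ell\circ y(t')=\psi(t')\ell$. It is therefore an
$(N(F_S),\psi_{N,T_0})$-functional. Finally, $\ell(\phi)=1$ by
\eqref{eq:profile} with $\mu=\lambda$.
\end{proof}

\subsection{}
The transfer theorem shows that no such vector can exist. This proves
Theorem \ref{ithm:B}.

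\begin{thm}\label{thm:local-global}
Let $\pi$ be a genuine cuspidal representation of $\Mp_4(\A)$, let
$D_0\in F^\times$, and let $S$ be a finite set of places containing the
infinite places. Assume that
\begin{itemize}
\item $\pi_v$ is $D_0$-generic for all $v\in S$, and
\item $\pi_v$ is good for all $v\notin S$.
\end{itemize}
Then $\pi$ is globally $D$-generic for some
$D\in F^\times\cap D_0(F_S^\times)^2$.
\end{thm}
\begin{proof}
Suppose not, and let $\phi$ and $\ell$ be as in Proposition
\ref{prop:vector}.

Put $T_1=\diag(D_0,-D_0)$. For $T\in\Sym_2(F_S)$ near $T_1$, write
$\alpha=T_{11}$ and $\delta=\det(T)/T_{11}$. Choose an open neighbourhood
$\Omega$ of $T_1$ on which $\alpha\in C$, and on which $-\delta/\alpha$ has
an analytic square root $s\in F_S^\times$. For $T\in\Omega$, put
\[
\gamma=\begin{pmatrix}\alpha&\alpha\\1&-1\end{pmatrix},\qquad
\gamma'=\begin{pmatrix}1&T_{12}/T_{11}\\0&1\end{pmatrix},\qquad
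a_T=\gamma\begin{pmatrix}1&0\\0&s\end{pmatrix}\gamma'.
\]
Then $T_0[\gamma]=\diag(\alpha,-\alpha)$ and
$\diag(\alpha,\delta)[\gamma']=T$, so that $T_0[a_T]=T$.

Suppose that $T\in\Omega\cap\Sym_2(F)$. Then $\alpha$, $\delta$, $\gamma$
and $\gamma'$ are rational. Moreover $W_\alpha=0$, because
$\alpha\in F^\times\cap C$. We apply \eqref{eq:rational} to $\gamma$, then
Theorem \ref{thm:transfer}, and then \eqref{eq:rational} to $\gamma'$.
Since $\phi\in K_S(T_0)$, the result is that
\begin{equation}\label{eq:kernel}
m(a_T)^{-1}\phi\in K_S(T)\quad\text{for all }T\in\Omega\cap\Sym_2(F).
\end{equation}

After shrinking $\Omega$, we may choose lifts of the $m(a_T)$ to $\tG(F_S)$
which depend continuously on $T$. Let $\beta$ be a smooth function with
compact support in $\Omega$, and with $\beta(T_1)=1$. Apply Lemma
\ref{lem:glue} to the group $N(F_S)$, prescribing the vector
$\beta(T)m(a_T)^{-1}\phi$ at the character $\psi_{N,T}$, and let $\phi^*$
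be the result. As $\ell\circ m(a_{T_1})$ is an
$(N(F_S),\psi_{N,T_1})$-functional, we have
\[
\ell(m(a_{T_1})\phi^*)=\ell(\phi)\neq0.
\]
In particular $\phi^*\ne0$.

On the other hand, $A_T(\phi^*\otimes\phi')=0$ for all $T\in\Sym_2(F)$ and
all $\phi'\in V^S$. For $T\in\Omega$ this follows from \eqref{eq:kernel},
and for $T\notin\Omega$ it holds because $\beta(T)=0$. By Fourier expansion
along $N$, every form $\phi^*\otimes\phi'$ vanishes at the identity. These
forms make up a space which is stable under $\tG(\A^S)$, so they vanish on
$G(F)\tG(\A^S)$. By weak approximation this set is dense in $\tG(\A)$.
Hence $\phi^*\otimes V^S=0$, which is a contradiction.
\end{proof}

\section{The main theorems}\label{sec:main}

\subsection{}
We can now prove Theorem \ref{ithm:A} and draw some consequences from it.

\begin{thm}\label{thm:main}
Let $F$ be a number field, and let $\Pi=\boxplus_i\Pi_i$ be an isobaric
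representation of $\GL_4(\A_F)$ whose summands are distinct cuspidal
representations of symplectic type. Let $S$ be a finite set of places, and
let $\chi_0$ be a quadratic character such that
$\epsilon(1/2,\Pi_i\otimes\chi_0)=1$ for every $i$.

Then there are infinitely many quadratic characters $\chi$ such that
$\chi_v=\chi_{0,v}$ for all $v\in S$ and $L(1/2,\Pi\otimes\chi)\ne0$.
\end{thm}
\begin{proof}
Replacing $\Pi$ by $\Pi\otimes\chi_0$, we may assume that $\chi_0=1$. Let
$\pi$ be given by Theorem \ref{thm:GI}. We enlarge $S$ so that it contains
the infinite places, and so that for $v\notin S$ the representation $\pi_v$
is good and $\Pi_v$ is unramified with symplectic Satake parameter. This is
possible by \eqref{eq:good}. Theorem \ref{thm:local-global}, with $D_0=1$,
shows that $\pi$ is globally $D$-generic for some $D$ which is a square in
$F_S$. By Theorem \ref{thm:Furusawa}, $\chi=\chi_D$ has the required
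properties.

We have shown that one such $\chi$ exists, for any $\Pi$, $S$ and $\chi_0$
as in the statement. Suppose that in our situation there were only finitely
many, say $\chi_1,\dots,\chi_r$. By weak approximation, there is a
quadratic character $\chi'$ which is trivial at the places in $S$ and is
different from every $\chi_j$.

Let $2n_i$ be the degree of $\Pi_i$. For $v\notin S$, the parameter of
$\Pi_{i,v}$ is a sum of $n_i$ pairs $\mu\oplus\mu^{-1}$ of unramified
characters. It follows that $\epsilon(1/2,\Pi_{i,v},\psi)=1$ and
$\epsilon(1/2,\Pi_{i,v}\otimes\chi'_v,\psi)=\chi'_v(-1)^{n_i}$. Since
$\prod_{v\notin S}\chi'_v(-1)=1$, we get
\[
\epsilon(1/2,\Pi_i\otimes\chi')=\epsilon(1/2,\Pi_i)=1.
\]
Choose a finite set $S'\supset S$ which contains, for each $j$, a place at
which $\chi'$ and $\chi_j$ differ. Applying the first paragraph to $S'$ and
$\chi'$ gives a character with the required properties which is not among
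the $\chi_j$. This is a contradiction.
\end{proof}

\begin{cor}\label{cor:two}
Let $\Pi_1$ and $\Pi_2$ be cuspidal representations of $\PGL_2(\A_F)$.
Suppose that there is a quadratic character $\chi_0$ with
$\epsilon(1/2,\Pi_1\otimes\chi_0)=\epsilon(1/2,\Pi_2\otimes\chi_0)=1$.
Then there are infinitely many quadratic characters $\chi$, agreeing with
$\chi_0$ at any given finite set of places, such that
\[
L(1/2,\Pi_1\otimes\chi)\,L(1/2,\Pi_2\otimes\chi)\ne0.
\]
\end{cor}
\begin{proof}
If $\Pi_1\not\cong\Pi_2$, apply Theorem \ref{thm:main} to
$\Pi_1\boxplus\Pi_2$. If $\Pi_1\cong\Pi_2$, this is the theorem of
\cite{Wal91} and \cite{FH95}.
\end{proof}

\begin{cor}
Let $A_1$ and $A_2$ be the abelian varieties over $\Q$ attached to two
newforms of weight two and trivial character. Suppose that the twists of
the two newforms by some quadratic character both have root number $+1$.
Then there are infinitely many fundamental discriminants $D$ for which the
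quadratic twists $A_1^D$ and $A_2^D$ both have finite Mordell--Weil group
and finite Tate--Shafarevich group.
\end{cor}
\begin{proof}
By the theorem of Kolyvagin and Logachev \cite{KL89}, both groups are
finite for the abelian variety of a newform of weight two and trivial
character whose central $L$-value is non-zero. Now apply Corollary
\ref{cor:two}.
\end{proof}

\begin{cor}
Let $\mathcal{L}(s,\chi)$ be one of the following families of
$L$-functions, indexed by the quadratic characters $\chi$ of $F$.
\begin{enumerate}
\item $L(s,\Sym^3\tau\otimes\chi)$, where $\tau$ is a cuspidal
representation of $\PGL_2(\A_F)$ which is neither dihedral nor tetrahedral.
\item $L(s,\tau\otimes(\chi\circ N_{F'/F}))$, where $F'/F$ is a quadratic
extension and $\tau$ is a cuspidal representation of $\PGL_2(\A_{F'})$
which is not isomorphic to its Galois conjugate.
\end{enumerate}
If some member of the family has root number $+1$, then
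$\mathcal{L}(1/2,\chi)\neq0$ for infinitely many $\chi$.
\end{cor}
\begin{proof}
In each case $\mathcal{L}(s,\chi)=L(s,\Pi\otimes\chi)$ for a self-dual
cuspidal representation $\Pi$ of $\GL_4(\A_F)$. In (1) it is the symmetric
cube of $\tau$ \cite{KS02}, and in (2) it is the automorphic induction of
$\tau$ \cite{AC89}. Up to finitely many Euler factors, $L(s,\Pi,\wedge^2)$
is $\zeta_F(s)L(s,\Sym^4\tau)$ in (1), and is the product of
$\zeta_{F'}(s)$ and a twisted Asai $L$-function of $\tau$ in (2). In both
cases the second factor has no zero at $s=1$ (see \cite{Kim03} and
\cite{Sha81}). So $\Pi$ is of symplectic type, and Theorem \ref{thm:main}
applies.
\end{proof}

Finally, we determine which of the packets of $\Mp_4$ that we have been
considering contain a globally generic member.

\begin{cor}
For a parameter $\Pi=\boxplus_i\Pi_i$, the following are equivalent.
\begin{enumerate}
\item There is a quadratic $\chi$ with
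$\epsilon(1/2,\Pi_i\otimes\chi)=1$ for every $i$.
\item Some genuine cuspidal representation of $\Mp_4(\A_F)$ with parameter
$\Pi$ is globally $D$-generic for some $D\in F^\times$.
\item There is a quadratic $\chi$ with $L(1/2,\Pi\otimes\chi)\ne0$.
\end{enumerate}
\end{cor}
\begin{proof}
Assume (1), with $\chi=\chi_a$. Apply Theorem \ref{thm:GI} to
$\Pi\otimes\chi_a$ and the additive character $t\mapsto\psi(at)$. With
respect to $\psi$, the resulting representation has parameter $\Pi$ and is
$a$-generic at every place. So (2) follows from \eqref{eq:good} and Theorem
\ref{thm:local-global}. Theorem \ref{thm:Furusawa} shows that (2) implies
(3), and the functional equations show that (3) implies (1).
\end{proof}

\appendix
\section{Cusp forms on $\SL_2$}\label{app:SL2}

\subsection{Generic representations}
Let $\delta\in F^\times$. A cuspidal representation of $\SL_2(\A)$ is
\emph{globally $\delta$-generic} if $c_\delta$ is non-zero on it. We use
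the following facts from \cite{LL79}.
\begin{itemize}
\item Every cuspidal representation of $\SL_2(\A)$ is a constituent of the
restriction of a cuspidal representation $\tau$ of $\GL_2(\A)$.
\item The restriction of $\tau_v$ to $\SL_2(F_v)$ has exactly one
$\delta$-generic constituent, and the Whittaker functional on that
constituent is unique up to a scalar.
\item If the restrictions of $\tau_v$ and $\tau'_v$ have a constituent in
common, then $\tau_v'$ is a twist of $\tau_v$.
\end{itemize}
We also use Theorems 4.1.1 and 4.1.2 of \cite{Ram00}. The first says that
the cuspidal spectrum of $\SL_2$ has multiplicity one. The second says that
two cuspidal representations of $\GL_2(\A)$ which are twists of each other
at almost every place are twists of each other globally.

\begin{lem}\label{lem:SL2}
Let $\sigma$ and $\sigma'$ be cuspidal representations of $\SL_2(\A)$.
\begin{enumerate}
\item If $\sigma_v$ is $\delta$-generic for every $v$, then $\sigma$ is
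globally $\delta$-generic.
\item If $\sigma$ and $\sigma'$ are globally $\delta$-generic, and
$\sigma_v\cong\sigma'_v$ for almost all $v$, then $\sigma=\sigma'$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose cuspidal representations $\tau$ and $\tau'$ of $\GL_2(\A)$ whose
restrictions contain $\sigma$ and $\sigma'$.

For (1), the functional $c_\delta$ is non-zero on $\tau$. So the
restrictions to $\SL_2(\A)$ of the forms in $\tau$ have a globally
$\delta$-generic constituent $\sigma''$. For each $v$, both $\sigma_v$ and
$\sigma''_v$ are the $\delta$-generic constituent of $\tau_v$. Thus
$\sigma\cong\sigma''$, and $\sigma=\sigma''$ by multiplicity one.

For (2), $\tau'$ is a twist of $\tau$. So for every $v$, both $\sigma_v$
and $\sigma'_v$ are the $\delta$-generic constituent of $\tau_v$. Again we
conclude by multiplicity one.
\end{proof}

\subsection{Changing the Fourier coefficient}
Let $f$ be a smooth cuspidal function on $\SL_2(F)\backslash\SL_2(\A)$
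which is fixed by a compact open subgroup of the finite adelic points. We
assume that $f$ and all of its derivatives are square-integrable, but not
that $f$ lies in a finite sum of cuspidal representations. Write
$f=\sum_\sigma f_\sigma$ for its spectral decomposition.

\begin{prop}\label{prop:SL2}
Let $S$ be a finite set of places containing the infinite places. Let
$\delta_0,\delta\in F^\times$ and $s\in F_S^\times$ satisfy
$\delta=\delta_0s^2$ in $F_S$. Assume that
\begin{itemize}
\item if $f_\sigma\ne0$, then $\sigma_v$ is $\delta_0$-generic for all
$v\notin S$, and
\item $c_{\delta_0}(gf)=0$ for all $g\in\SL_2(\A^S)$.
\end{itemize}
Then $c_\delta(h(s)^{-1}f)=0$.
\end{prop}
\begin{proof}
The spectral projections commute with differentiation, so the spectral
decomposition of any translate of $f$ converges in every Sobolev norm. On
functions of a fixed level, $c_\delta$ and $c_{\delta_0}$ are continuous
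for a Sobolev norm of large enough order. It is therefore enough to show
that $c_\delta(h(s)^{-1}f_\sigma)=0$ for each $\sigma$.

We may assume that $f_\sigma\ne0$ and that $\sigma$ is globally
$\delta$-generic. Then $\sigma_v$ is $\delta_0$-generic for $v\in S$,
because $\delta/\delta_0$ is a square in $F_v$. It is $\delta_0$-generic
for $v\notin S$ by assumption. By Lemma \ref{lem:SL2}(1), $\sigma$ is
globally $\delta_0$-generic.

Write $\sigma=\sigma_S\otimes\sigma^S$. We claim that
\begin{equation}\label{eq:isolate}
c_{\delta_0}(gf_\sigma)=0\quad\text{for all }g\in\SL_2(\A^S).
\end{equation}
Fix $g$, and choose a compact open subgroup $K=K_1\times K^S$ which fixes
$gf$, where $K^S\subset\SL_2(\A^S)$ and $K_1$ is supported at the finite
places in $S$. Let $M$ be the Hilbert space of $K$-invariant cuspidal
functions with finite Sobolev norm, of an order large enough that
$c_{\delta_0}$ is continuous on $M$. The Hecke algebra $\CH$ of
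$(\SL_2(\A^S),K^S)$ acts on $M$ by an algebra of bounded operators which is
closed under adjoints, and $M$ is the Hilbert direct sum of its
$\CH$-isotypic components.

Let $M_0$ be the closure of $\CH\cdot gf$. By assumption, $c_{\delta_0}$
vanishes on $M_0$. The orthogonal projection onto $M_0$ commutes with
$\CH$, so it preserves each isotypic component. It follows that $M_0$
contains the isotypic components of $gf$. One of these is
$\sum_{\sigma'}gf_{\sigma'}$, where $\sigma'$ runs over the cuspidal
representations with $(\sigma')^S\cong\sigma^S$. By Lemma
\ref{lem:SL2}(2), the functional $c_{\delta_0}$ vanishes on every such
$\sigma'$ other than $\sigma$. This proves \eqref{eq:isolate}.

By the uniqueness of local Whittaker functionals, the restriction of
$c_{\delta_0}$ to $\sigma$ has the form $\lambda_S\otimes\lambda^S$, and
both factors are non-zero. Since $\sigma^S$ is irreducible,
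\eqref{eq:isolate} implies that
\[
(\lambda_S\otimes\mathrm{id})(f_\sigma)=0\quad\text{in }\sigma^S.
\]
Finally, for $t\in F_S$ we have $h(s)^{-1}u(t)=u(s^{-2}t)h(s)^{-1}$. The
functional $c_\delta\circ h(s)^{-1}$ is therefore equivariant under
$u(F_S)$ for the character $\psi(\delta s^{-2}t)=\psi(\delta_0t)$. By
uniqueness again, its restriction to $\sigma$ is $\lambda_S\otimes\lambda'$
for some linear form $\lambda'$ on $\sigma^S$. So it vanishes on
$f_\sigma$, as required.
\end{proof}

\end{document}
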